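\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,a4wide}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cor}{cor}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gm}{\mathfrak m}

\begin{document}

\begin{abstract}
We study points defined over solvable extensions on surfaces of Kodaira
dimension zero. We prove that there exist torsors under abelian surfaces over
$\QQ(t)$, and over $\CC(t)$, that have no such point. So P\'al's conjecture on
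genus one curves does not extend to dimension two. We also construct a K3
surface and an Enriques surface over $\CC(t)$ without solvable points.
\end{abstract}

\title{Surfaces of Kodaira dimension zero without solvable points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, absolutely integral variety over a field $K$. A
point on $X$ is called \emph{solvable} if it is defined over a finite normal
extension of $K$ with solvable automorphism group. In characteristic zero, this
means that its coordinates can be expressed by radicals. A polynomial equation
in one variable usually has no such solution. A variety of positive dimension
has points over many different extensions, however, and one would like to know
which classes of varieties always have a solvable point. We consider this
question for torsors under abelian varieties and for surfaces of Kodaira
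dimension zero.

In 2004, P\'al proved that curves of genus $0$, $2$, $3$ or $4$ have solvable
points over any field, and he constructed curves without solvable points in every
genus at least $40$~\cite{Pal1}. In 2008, \c{C}iperiani and Wiles found solvable
points on the genus one curves over $\QQ$ that are everywhere locally trivial and
have a semistable Jacobian~\cite{CW}. P\'al conjectures that every torsor under
an elliptic curve, over any field, has a solvable point. He proved this for
torsors of $p$-power order over a complete discretely valued field with perfect
residue field of characteristic $p$~\cite{Pal2}. In higher dimension, Wooley
obtained solvable points over number fields when the dimension is large in terms
of the degree~\cite{Woo}. To our knowledge, the question was open for torsors
under abelian surfaces, and no surface of Kodaira dimension zero without solvable
points was known.

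In this paper we show that the analogue of P\'al's conjecture for abelian
surfaces is false. Let $k$ be a field that is not algebraic over a finite field
and has characteristic different from $2$ and $3$. Over every finitely generated
transcendental extension of $k$ we construct a torsor under the Jacobian of a
genus $2$ curve that has no solvable point (Theorem~\ref{th:general}). In these
characteristics, this covers all finitely generated fields except finite and
global ones. Over $\CC(t)$ we give one abelian surface that has such a torsor of
order $p$ for every prime $p\ge 5$ (Theorem~\ref{th:pencil}). We also find a K3
surface and an Enriques surface over $\CC(t)$ without solvable points
(Theorem~\ref{th:k3}). Enriques surfaces without \emph{rational} points over the
function field of a complex curve were constructed by Graber, Harris, Mazur and
Starr~\cite{GHMS}. The one remaining class in Kodaira dimension zero is that of
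bielliptic surfaces. For them the question is equivalent to P\'al's conjecture,
which we do not settle.

The curves in \cite{Pal1} degenerate into configurations whose components are
permuted by a non-solvable Galois group. We use this idea for K3 and Enriques
surfaces, with the icosahedral degeneration studied by Stevens~\cite{Ste} and by
Altmann and Christophersen~\cite{AC}. It is not suited to abelian surfaces,
because finite subgroups of $\GL_2(\ZZ)$ are solvable. Our abelian surfaces have
good ordinary reduction instead, at a valuation with residue characteristic $p$,
and the obstruction comes from wild inertia acting by translations on the
reduction. P\'al observed that wild inertia may survive all solvable base
changes~\cite[Lemma 5.2]{Pal2}, and he suggested using this to construct new
curves without solvable points. We combine this observation with the monodromy
theorem of Ekedahl and Faltings--Chai for ordinary abelian varieties. Monodromy
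on the ordinary locus has been applied to resolvent problems by Farb, Kisin and
Wolfson~\cite{FKW}.

Section~\ref{sec:gen} describes the obstruction and a general way of constructing
torsors that exhibit it. We apply this to Jacobians of genus $2$ curves in
Section~\ref{sec:ab}. Section~\ref{sec:k3} deals with K3 and Enriques surfaces.
The cases that remain open are discussed in Section~\ref{sec:rem}.

\section{Definitions and generalities}\label{sec:gen}

Sections~\ref{sec:solv} and~\ref{sec:val} fix the notation. The obstruction is
presented in Section~\ref{sec:red}. We produce wildly ramified cohomology classes
over a henselian field in Sections~\ref{sec:char} and~\ref{sec:ram}, and we turn
them into torsors over the ground field in Section~\ref{sec:cons}. We refer to
\cite{EP} for valuations and to \cite[Chapter I]{NSW} for group cohomology.

\subsection{Solvable points}\label{sec:solv}

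Let $K$ be a field, let $\bar K$ be an algebraic closure, and let
$K_s\subset \bar K$ be the separable closure. For an intermediate field $E$ we
set $\Gamma_E=\Aut(\bar K/E)$. We write $\Gamma=\Gamma_K$.

Let $X$ be a variety over $K$ and let $S$ be a finite group. We say that $X$
\emph{requires} $S$ if, for every finite normal extension $E/K$ such that
$X(E)\neq\emptyset$, the group $S$ is a quotient of a subgroup of
$\Aut(E/K)=\Gamma/\Gamma_E$. We do not ask that $E/K$ be separable. A variety that
requires a non-solvable group has no solvable point.

\subsection{Valuations}\label{sec:val}

All our valuations are non-trivial and take real values. Let $v$ be a valuation
on $K$, with residue field $\kappa$. We fix an extension of $v$ to $\bar K$. Its
residue field is an algebraic closure $\bar\kappa$ of $\kappa$. For an
intermediate field $E$ we denote by $\cO_E$, $\gm_E$ and $\kappa_E$ the valuation
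ring, its maximal ideal and the residue field.

Let $D\subset\Gamma$ be the decomposition group and let $I\subset D$ be the
inertia group. The quotient $D/I$ is $\Gamma_\kappa=\Aut(\bar\kappa/\kappa)$. The
subfield $F$ of $K_s$ fixed by $D$ is the henselization of $K$. Since $v$ has rank
one, $K$ is dense in $F$.

\subsection{Reduction of torsors}\label{sec:red}

Let $A$ be an abelian variety over $K$ that extends to an abelian scheme over
$\cO_K$, with special fiber $\bar A$. Reduction defines a $D$-equivariant
homomorphism
\[r : A(\bar K)\longrightarrow \bar A(\bar\kappa).\]
Let $X$ be a torsor under $A$. A point $x_0\in X(K_s)$ defines a cocycle
$\xi(\sigma)=\sigma x_0-x_0$ on $\Gamma$. The map $r\circ \xi$ is a cocycle on $D$
with values in a module on which $I$ acts trivially. So its restriction
\[\varphi : I\longrightarrow \bar A(\bar\kappa)\]
is a homomorphism that does not depend on $x_0$, and it satisfies
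\begin{equation}\label{eq:equiv}
\varphi(\sigma\tau\sigma^{-1})=\sigma\varphi(\tau)
\quad\text{for $\sigma\in D$ and $\tau\in I$.}
\end{equation}
In particular $\varphi(I)$ is a finite $\Gamma_\kappa$-module.

Assume that $X$ has a point $x$ over a finite normal extension $E/K$. Write
$x=x_0-y$ with $y\in A(\bar K)$. Then $\xi(\sigma)=\sigma y-y$ for all
$\sigma\in\Gamma_E$. So $\varphi$ vanishes on $I\cap\Gamma_E$. Now let
$\sigma\in D\cap\Gamma_E$ and $\tau\in I$. Both $D\cap\Gamma_E$ and $I$ are normal
in $D$, so the commutator $\sigma\tau\sigma^{-1}\tau^{-1}$ lies in
$I\cap\Gamma_E$. Equation~(\ref{eq:equiv}) gives
\[\sigma\varphi(\tau)=\varphi(\tau).\]
The action of $D$ on $\varphi(I)$ thus factors through $D/(D\cap\Gamma_E)$, which
is a subgroup of $\Aut(E/K)$. We obtain the following variant of
\cite[Lemma 5.2]{Pal2}.

\begin{lemma}\label{lem:obs}
The torsor $X$ requires the image of $\Gamma_\kappa$ in $\Aut(\varphi(I))$.
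\end{lemma}

\subsection{Characters of order $p$}\label{sec:char}

Until the end of Section~\ref{sec:gen} we assume that $\kappa$ has characteristic
$p>0$. When $K$ has characteristic zero we fix a primitive $p$-th root of unity
$\zeta$ and we set $\lambda=\zeta-1$, so that $v(p)=(p-1)v(\lambda)$. When $K$ has
characteristic $p$ we set $\zeta=1$.

Let $N$ be a finite separable extension of $F$. We say that $a\in N^*$ is an
\emph{approximate $p$-th power} in $N$ if it belongs to $(1+\gm_N)(N^*)^p$. If $a$
becomes an approximate $p$-th power in a finite separable extension $N'/N$, then
it is already one in $N$ in the two following cases.
\begin{enumerate}
\item The degree $n$ of $N'/N$ is prime to $p$. Taking norms shows that $a^n$ is
an approximate $p$-th power in $N$, and then so is $a$.
\item The extension $N'/N$ is unramified. The value groups are equal, so there is
$c\in N^*$ with $v(a)=pv(c)$. The residue of $a/c^p$ is a $p$-th power in
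$\kappa_{N'}$. It is a $p$-th power in $\kappa_N$ because $\kappa_{N'}/\kappa_N$ is
separable.
\end{enumerate}

Assume that $N$ contains $\zeta$. To $a\in N$ we associate a character
$\chi_a:\Gamma_N\rightarrow\FF_p$. In characteristic $p$ we choose $b$ with
$b^p-b=a$ and we set $\chi_a(\sigma)=\sigma b-b$. In characteristic zero we assume
that $1+\lambda^pa\neq 0$, we choose $b$ with
\[(1+\lambda b)^p=1+\lambda^pa,\]
and we define $\chi_a$ by
$\sigma(1+\lambda b)=\zeta^{\chi_a(\sigma)}(1+\lambda b)$. In both cases
$a=\wp(b)$, where $\wp$ is a monic polynomial of degree $p$ with coefficients in
$\cO_N$.

Assume that $v(a)<0$. Then $v(b)<0$ and
\[v(a-b^p)\ge (p-1)v(b)>pv(b)=v(a).\]
So $a$ is an approximate $p$-th power in $N(b)$. If $\chi_a$ vanishes on
$I\cap\Gamma_N$ then $N(b)/N$ is unramified, and case (2) above applies. This
proves the next lemma.

\begin{lemma}\label{lem:char}
If $v(a)<0$ and $a$ is not an approximate $p$-th power in $N$, then $\chi_a$ does
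not vanish on $I\cap\Gamma_N$.
\end{lemma}

\subsection{Ramified classes}\label{sec:ram}

We now assume that $\kappa$ is not perfect. Let $P$ be a finite
$\FF_p[\Gamma_\kappa]$-module and let $T\in P$ be non-zero. We regard $P$ as a
$D$-module. Its splitting field $F(P)$ is unramified over $F$. We set
\[N=F(P)(\zeta)\quad\text{and}\quad\Delta=\Gal(N/F).\]
The inertia subgroup $\Delta_0\subset\Delta$ has order dividing $p-1$, and
$\kappa_N/\kappa$ is Galois with group $\Delta/\Delta_0$. Every character
$\chi:\Gamma_N\rightarrow\FF_p$ defines a class $\chi T\in H^1(\Gamma_N,P)$. We
look for a $\chi$ such that the corestriction of this class to $D$ does not vanish
on $I$.

Let $\pi$ be a non-zero element of $\gm_F$. In characteristic zero we take
$\pi=p$. Let $w\in\cO_F$ be a unit whose residue is not a $p$-th power. At least
one of $1/\pi$ and $w/\pi$ is not an approximate $p$-th power in $F$. Call it
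$a_0$. By Section~\ref{sec:char}, it is not an approximate $p$-th power in $N$
either.

Let $\ell:P\rightarrow\FF_p$ be a linear form with $\ell(T)=1$. For
$\gamma\in\Delta$ let $c_\gamma$ be an integer that reduces to $\ell(\gamma T)$.
Its class modulo $p$ depends only on the image of $\gamma$ in $\Delta/\Delta_0$.
The automorphisms of $\kappa_N$ are linearly independent and $\#\Delta_0$ is prime
to $p$. So there exists $\theta\in\cO_N$ such that
\[\eta=\sum_{\gamma\in\Delta}c_\gamma\,\gamma(\theta)\]
is a unit. We set $a=a_0\theta^p$. The restriction of $\cor_{N/F}(\chi_aT)$ to
$\Gamma_N$ is the homomorphism $\sum_\gamma({}^\gamma\chi_a)\,\gamma T$, where
${}^\gamma\chi_a(\sigma)=\chi_a(\gamma^{-1}\sigma\gamma)$. Composing with $\ell$
we find the character
\[\psi=\sum_{\gamma\in\Delta}c_\gamma\,{}^\gamma\chi_a .\]
We claim that
\begin{equation}\label{eq:psi}
\psi=\chi_{a'}\quad\text{for some}\quad a'\in a_0\,\eta^p\,(1+\gm_N).
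\end{equation}

In characteristic $p$ the map $a\mapsto\chi_a$ is additive and
${}^\gamma\chi_a=\chi_{\gamma(a)}$. So we can take $a'=a_0\eta^p$.

In characteristic zero, let $\omega_\gamma$ be an integer such that
$\gamma(\zeta)=\zeta^{\omega_\gamma}$, and let $n_\gamma$ be an integer such that
$n_\gamma\omega_\gamma\equiv c_\gamma \bmod p$. We set $\epsilon=\lambda^pa_0$ and
$u=1+\epsilon\theta^p$. Note that $v(\epsilon)=v(\lambda)>0$. The character
$\chi_a$ is the Kummer character of $u$, and the Kummer character of $\gamma(u)$ is
$\omega_\gamma\,{}^\gamma\chi_a$. So $\psi$ is the Kummer character of
$u'=\prod_\gamma\gamma(u)^{n_\gamma}$. We have
$\gamma(\lambda)/\lambda\equiv\omega_\gamma \bmod \gm_N$, hence
$\gamma(\epsilon)/\epsilon\equiv\omega_\gamma^p\equiv\omega_\gamma \bmod \gm_N$. It
follows that
\[u'\equiv 1+\epsilon\sum_{\gamma\in\Delta}n_\gamma\omega_\gamma\,\gamma(\theta)^p
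\equiv 1+\lambda^pa_0\eta^p \mod \epsilon\,\gm_N .\]
This proves (\ref{eq:psi}). By Lemma~\ref{lem:char}, the character $\psi$ does not
vanish on $I\cap\Gamma_N$.

\begin{lemma}\label{lem:ram}
With the notation above, there is a character $\chi:\Gamma_N\rightarrow\FF_p$ such
that the class $\cor_{N/F}(\chi T)\in H^1(D,P)$ has non-zero restriction to $I$.
\end{lemma}

\subsection{Constructing torsors}\label{sec:cons}

We still assume that $\kappa$ is not perfect. Let $A$ be as in
Section~\ref{sec:red}. We set
\[M=A[p](K_s)\quad\text{and}\quad P=\bar A[p](\bar\kappa).\]
We assume that $P$ is a simple $\Gamma_\kappa$-module and that $r(M)=P$. The latter
condition always holds in characteristic zero, because the $p$-torsion of an
abelian scheme is finite and flat. We choose $\tilde T\in M$ such that
$T=r(\tilde T)$ is non-zero. Let $L=K(M)(\zeta)$ and $N=F(P)(\zeta)$. So $N$ is
contained in $LF$.

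We first need a character $\chi:\Gamma_{LF}\rightarrow\FF_p$ such that
$\cor_{LF/F}(\chi T)$ does not vanish on $I$. When $LF=N$ it is provided by
Lemma~\ref{lem:ram}. It also exists when $\Gamma$ has cohomological dimension at
most one. Indeed the map
\[\FF_p[\Gal(LF/F)]\longrightarrow P,\qquad \gamma\longmapsto\gamma T,\]
is onto because $P$ is simple. The group $D$ has cohomological dimension at most
one, so the induced map on $H^1(D,-)$ is onto as well. By Shapiro's lemma, this
means that every class in $H^1(D,P)$ has the form $\cor_{LF/F}(\chi T)$. We apply
this to the class given by Lemma~\ref{lem:ram}.

The character $\chi$ is the Kummer or Artin--Schreier character of an element of
$LF$, and it is unchanged if we slightly move this element. The valuation $v$ has
finitely many extensions to $L$ and they are independent. By weak approximation
there is a character $\tilde\chi:\Gamma_L\rightarrow\FF_p$ that restricts to $\chi$
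on $\Gamma_{LF}$ and vanishes on the decomposition groups of all other extensions
of $v$ to $L$. We set
\[\xi=\cor_{L/K}(\tilde\chi\,\tilde T)\in H^1(\Gamma,M).\]
In the double coset formula for the restriction of $\xi$ to $D$, every term
vanishes except $\cor_{LF/F}(\chi\tilde T)$. The image of this term by $r$ is
$\cor_{LF/F}(\chi T)$.

Let $X$ be the torsor under $A$ defined by $\xi$. The associated module
$\varphi(I)$ is a non-zero submodule of $P$, so it is equal to $P$. In particular
$X$ is not trivial. We conclude with Lemma~\ref{lem:obs}.

\begin{lemma}\label{lem:cons}
Let $A/K$ be an abelian variety with good reduction at a valuation whose residue
field $\kappa$ is imperfect of characteristic $p$. Assume that $P$ is simple and
that $r(M)=P$. Assume further that one of the following conditions holds:
\begin{enumerate}
\item[(a)] the group $\Gamma$ has cohomological dimension at most one,
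\item[(b)] all points in $M$ are defined over $F(P)(\zeta)$.
\end{enumerate}
Then there is a torsor of order $p$ under $A$ that requires the image of
$\Gamma_\kappa$ in $\Aut(P)$.
\end{lemma}

\section{Abelian surfaces}\label{sec:ab}

We apply Lemma~\ref{lem:cons} to Jacobians of genus $2$ curves, in such a way that
$\Gamma_\kappa$ acts on $P$ through the full group $\GL_2(\FF_p)$. This action is
irreducible. Throughout this section $p\ge 5$ is a prime, so that $\GL_2(\FF_p)$ is
not solvable. Section~\ref{sec:moduli} collects the facts we need about moduli
spaces. We use condition (a) in Section~\ref{sec:pencil} and condition (b) in
Section~\ref{sec:other}.

\subsection{Generalities}\label{sec:moduli}

We work over $\ZZ[1/6]$. Let $U\subset\mathbb A^7$ be the open set of binary sextic
forms with non-zero discriminant. For a point $f$ of $U$ we denote by $J_f$ the
Jacobian of the curve $y^2=f$. Let $\cM_2$ be the moduli stack of smooth genus $2$
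curves and let $\cA_2$ be that of principally polarized abelian surfaces. We use
three known results.
\begin{enumerate}
\item The morphism $U\rightarrow\cM_2$ is a $\GL_2$-torsor \cite{Vis,AV}.
\item The Torelli morphism $\cM_2\rightarrow\cA_2$ is an open immersion \cite{OS}.
\item The ordinary locus in $\cA_2\otimes\bar\FF_p$ is connected, and its
fundamental group acts through the full group $\GL_2(\ZZ_p)$ on the Tate module of
the \'etale quotient of the universal $p$-divisible group. This is due to Ekedahl
\cite{Eke} and to Faltings and Chai \cite[Chapter V, \S 7]{FC}.
\end{enumerate}
Let $U^{\rm o}\subset U\otimes\FF_p$ be the open set where $J_f$ is ordinary. Let
\[V\longrightarrow U^{\rm o}\]
be the \'etale $\GL_2(\FF_p)$-cover that classifies bases of the \'etale quotient of
$J_f[p]$. By the three results above, $V$ is geometrically connected. Being smooth,
it is absolutely irreducible. If $\bar f\in U^{\rm o}(\kappa)$ and the fiber of $V$
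above $\bar f$ is connected, then $\Gamma_\kappa$ acts on
$J_{\bar f}[p](\bar\kappa)$ through the full group $\GL_2(\FF_p)$.

\subsection{A pencil over the complex numbers}\label{sec:pencil}

Let $f$ and $g$ be two complex sextic forms whose $14$ coefficients are
algebraically independent over $\QQ$. We set $K=\CC(t)$ and $A=J_{f+tg}$.

We complete these coefficients into a transcendence basis of $\CC$ over $\QQ$. We
take the Gauss extension of the $p$-adic valuation with respect to this basis, and
we extend it to $\CC$. The residue field $k_0$ is algebraically closed, and the
coefficients of the reduced forms $\bar f$ and $\bar g$ are algebraically
independent over $\FF_p$. Let $v$ be the Gauss extension to $\CC(t)$. Its residue
field $\kappa=k_0(t)$ is not perfect.

The surface $A$ has good reduction at $v$, and $\bar A=J_{\bar f+t\bar g}$. The line
$t\mapsto\bar f+t\bar g$ is a generic line in $\mathbb A^7$ over $\FF_p$. Bertini's
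irreducibility theorem \cite[Chapter I, \S 6]{Jou} asserts, in any characteristic,
that the inverse image of a generic line by a dominant morphism from an absolutely
irreducible variety to an affine space is absolutely irreducible. We apply it to
$V\rightarrow\mathbb A^7$. We find that $\bar A$ is ordinary and that
$\Gamma_\kappa$ acts on $P$ through $\GL_2(\FF_p)$. Condition (a) in
Lemma~\ref{lem:cons} holds by Tsen's theorem. The surface $A$ does not depend on
$p$, so we have proved the following.

\begin{theorem}\label{th:pencil}
Let $f$ and $g$ be complex binary sextic forms whose coefficients are algebraically
independent over $\QQ$. Let $A$ be the Jacobian of the curve $y^2=f+tg$ over
$\CC(t)$. For every prime $p\ge 5$ there is a torsor $X_p$ of order $p$ under $A$
that requires $\GL_2(\FF_p)$. In particular $X_p$ has no solvable point.
\end{theorem}

One still finds no point on $X_p$ if, besides radicals, one is allowed to solve
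arbitrary equations of degree less than $p$. Indeed the Galois group of the normal
closure of such a tower embeds in an iterated wreath product of cyclic groups and
symmetric groups of degree less than $p$. Its non-abelian simple subquotients have
order prime to $p$, so $\PSL_2(\FF_p)$ is not among them.

The obstruction is not detected by the places of $\CC(t)$ over $\CC$. There are
only finitely many such places where $X_p$ has no local point or $A$ is not
semistable. Let $K_1/\CC(t)$ be a cyclic extension of sufficiently divisible degree
that is totally ramified at all of them. Over $K_1$ the surface $A$ is semistable
and $X_p$ has points everywhere locally, as in the hypotheses of \cite{CW}. Yet
$X_p$ has no solvable point over $K_1$, because such a point would be solvable over
$\CC(t)$.

\subsection{Other base fields}\label{sec:other}

Let $k$ be a field that is not algebraic over a finite field and has characteristic
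different from $2$ and $3$. If this characteristic is positive we call it $p$.
Otherwise $p\ge 5$ is any prime. The field $k$ has a valuation with residue field
$k_0$ of characteristic $p$: we extend either the $p$-adic valuation of $\QQ$ or the
$z$-adic valuation of a rational subfield $\FF_p(z)$.

Let $K$ be a finitely generated extension of $k$, with transcendence basis
$t_1,\dots,t_n$ where $n\ge 1$. Let $v$ be an extension to $K$ of the Gauss
valuation on $k(t_1,\dots,t_n)$. Its residue field $\kappa$ is a finite extension of
$k_0(t_1,\dots,t_n)$. So it is imperfect and Hilbertian \cite[Theorem 13.4.2]{FJ}.
Since $V$ is absolutely irreducible, there is a form $\bar f\in U^{\rm o}(\kappa)$
above which the fiber of $V$ is connected. We lift it to $f\in U(\cO_K)$ and we
consider the abelian scheme $B=J_f$.

We denote by $\bar f^{(p)}$ the form obtained by raising the coefficients of
$\bar f$ to the $p$-th power. We set $P=J_{\bar f^{(p)}}[p](\bar\kappa)$. The
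relative Frobenius identifies this module with $J_{\bar f}[p](\bar\kappa)$. So
$\Gamma_\kappa$ acts on it through $\GL_2(\FF_p)$. We look for a lift of
$\bar f^{(p)}$ to $\cO_K$ whose Jacobian satisfies condition (b).

\subsubsection{If $K$ has characteristic $p$}
We take $A=J_{f^{(p)}}=B^{(p)}$. The kernel of the Verschiebung
$B^{(p)}\rightarrow B$ is a finite \'etale subgroup scheme of order $p^2$ over
$\cO_K$. An abelian surface in characteristic $p$ has at most $p^2$ geometric points
killed by $p$. So $M$ is the group of $K_s$-points of this kernel, and
$r:M\rightarrow P$ is an isomorphism of $D$-modules. Condition (b) holds.

\subsubsection{If $K$ has characteristic zero}
We first work over the henselian ring $\cO_F$. The identity component $B[p]^0$ of
$B[p]$ is finite and flat of order $p^2$, and its Cartier dual is \'etale. So it is
maximal isotropic for the Weil pairing, and the quotient
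\[B_0=B/B[p]^0\]
is a principally polarized abelian scheme. On the special fiber, $B[p]^0$ is the
kernel of Frobenius. So the special fiber of $B_0$ is $J_{\bar f^{(p)}}$ with its
canonical polarization. By (2) in Section~\ref{sec:moduli}, the morphism
$\Spec\cO_F\rightarrow\cA_2$ defined by $B_0$ factors through $\cM_2$. A
$\GL_2$-torsor over a local ring is trivial, and
$\GL_2(\cO_F)\rightarrow\GL_2(\kappa)$ is onto. So (1) gives a form
$f_0\in U(\cO_F)$ that reduces to $\bar f^{(p)}$ and satisfies $B_0=J_{f_0}$.

The group scheme $B_0[p]$ contains the \'etale subgroup scheme $B[p]/B[p]^0$ of order
$p^2$. So it is the product of this subgroup and of its identity component, and the
two factors are Cartier dual to each other. We deduce an isomorphism of $D$-modules
\[J_{f_0}[p](\bar K)\simeq P\oplus\Hom(P,\mu_p).\]
All these points are thus defined over $N=F(P)(\zeta)$.

The $p$-torsion of the universal Jacobian is finite and \'etale over $U\otimes\QQ$.
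By the implicit function theorem over the henselian field $N$, all points in
$J_{f_1}[p]$ are defined over $N$ as soon as $f_1\in U(\cO_F)$ is close enough to
$f_0$. Since $K$ is dense in $F$, we can choose such an $f_1$ in $U(\cO_K)$ with
reduction $\bar f^{(p)}$. Then $A=J_{f_1}$ satisfies condition (b).

\medskip

Lemma~\ref{lem:cons} applies in both cases.

\begin{theorem}\label{th:general}
Let $k$ be a field that is not algebraic over a finite field. Let $p\ge 5$ be a
prime and assume that $k$ has characteristic $0$ or $p$. Let $K$ be a finitely
generated transcendental extension of $k$. There exist a genus $2$ curve over $K$ and
a torsor of order $p$ under its Jacobian that requires $\GL_2(\FF_p)$. This torsor
has no solvable point.
\end{theorem}

The theorem applies for instance to $\QQ(t)$ and to $\FF_p(t_1,t_2)$. Taking products
with an elliptic curve, we obtain torsors without solvable points in every dimension
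at least two.

\section{K3 and Enriques surfaces}\label{sec:k3}

We now use a valuation with residue characteristic zero, and a surface that
degenerates into twenty planes arranged as the faces of an icosahedron. This
degeneration appears in \cite[5.9]{Ste}. We need it to be equivariant under the full
symmetry group, so we construct it in Section~\ref{sec:ico} and check the smoothness
of its generic fiber in Section~\ref{sec:smooth}. We twist it in
Section~\ref{sec:twist}.

\subsection{An icosahedral degeneration}\label{sec:ico}

Let $\Sigma$ be the boundary complex of the icosahedron. Its automorphism group is
$G=A_5\times\langle\iota\rangle$, where $\iota$ is the antipodal map. Let $\CC[x]$ be
the polynomial ring with one variable $x_a$ for each of the $12$ vertices. Let
$\mathfrak a$ be the ideal generated by the products $x_cx_d$, where $c$ and $d$ are
distinct and not adjacent. We set
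\[R=\CC[x]/\mathfrak a\quad\text{and}\quad Y=\operatorname{Proj}R\subset\PP^{11}.\]
A point lies on $Y$ if and only if its non-zero coordinates are indexed by a simplex
of $\Sigma$. Because $\Sigma$ is a sphere, $Y$ is a connected Gorenstein surface with
trivial dualizing sheaf and $H^1(Y,\cO_Y)=0$. See \cite[Chapter 5]{BH}.

Two vertices $c$ and $d$ at distance two have exactly two common neighbors $a$ and
$b$. These form an edge whose link consists of $c$ and $d$. According to
\cite[Theorem 4.6]{AC}, the $36$ quadrics
\begin{equation}\label{eq:first}
x_cx_d-s\,x_ax_b\quad\text{for $c$ and $d$ at distance two,}\qquad\text{and}\qquad
x_cx_{\iota(c)}
\end{equation}
define a flat deformation of $R$ over $\CC[s]/s^2$. It is stable under $G$.

The functor of flat homogeneous deformations of the ideal $\mathfrak a$ is
pro-representable. Its obstructions lie in the degree zero part of the cotangent
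module $T^2_R$. By \cite[Theorem 4.1 and Proposition 4.2]{AC}, this part is a direct
sum of graded pieces of the modules $T^2$ attached to the links of the non-empty
simplices. These links are pentagons, pairs of points, or empty, and their pieces
vanish by \cite[Proposition 4.8]{AC}. So the functor is pro-represented by a power
series ring.

An action of a finite group on a power series ring over $\CC$ can be linearized. So
every $G$-invariant tangent vector is tangent to a formal arc fixed by $G$. We obtain
a closed subscheme
\[\cY\subset\PP^{11}_{\CC[[s]]}\]
that is flat over $\CC[[s]]$ and stable under $G$. It is defined by $36$ quadrics
congruent to those in (\ref{eq:first}) modulo $s^2$.

\subsection{The generic fiber}\label{sec:smooth}

We prove that the generic fiber of $\cY$ is smooth. Consider a closed point of $Y$ in
the chart $x_a=1$. Call $y_i$, for $i\in\ZZ/5\ZZ$, the variables attached to the
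neighbors of $a$ in cyclic order. The six equations that lift the monomials $x_ax_d$
allow us to eliminate the six other variables. By flatness, the completed local ring
of $\cY$ is then defined in the variables $y_0,\dots,y_4,s$ by five equations
\[F_i=y_{i-1}y_{i+1}-s\,y_i-s^2h_i,\]
where the $h_i$ are power series. This ring is equidimensional of dimension $3$.

Assume that some $y_i$ is non-zero at our point. The Jacobian determinant of
$(F_{i-1},F_{i+1},F_i)$ with respect to $(y_{i-2},y_{i+2},s)$ takes the value
$-y_i^3$ there. So the local ring is regular.

Assume now that the point is the origin. We have
\[y_{i+2}F_i-y_{i+1}F_{i+3}+sF_{i+1}-sF_{i+2}
=s^2\bigl((1-h_i)y_{i+2}+(h_{i+3}-1)y_{i+1}+s(h_{i+2}-h_{i+1})\bigr).\]
By flatness the last factor lies in the ideal generated by the $F_j$. So it has no
linear term, and $h_i(0)=1$. The initial form of $F_i$ is therefore
\[Q_i=y_{i-1}y_{i+1}-s\,y_i-s^2.\]
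The Jacobian matrix of the $Q_i$ has rank at least $3$ at each of their common zeros
in $\PP^5$. When $s=0$ this follows from the determinant computed above. When $s=1$,
the vanishing of $y_j$ forces $y_{j-1}=y_{j+1}=-1$. Since $5$ is odd, there is then an
index $i$ such that $y_iy_{i+1}\neq 0$. The Jacobian determinant of
$(Q_{i+1},Q_i,Q_{i+2})$ with respect to $(y_{i+2},y_{i-1},y_{i+3})$ is
$y_iy_{i+1}^2\neq 0$. It follows that the blow-up of the completed local ring at its
maximal ideal is regular at all closed points. So the singularity at the origin is
isolated.

Every point of the generic fiber specializes to a closed point of $Y$. So the generic
fiber is regular, and it is smooth because the characteristic is zero. The relative
dualizing sheaf of $\cY$ is invertible and trivial on $Y$. It is trivial because
$H^1(Y,\cO_Y)=0$. By semicontinuity the generic fiber is geometrically connected and
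has irregularity zero. So it is a K3 surface.

No non-empty simplex of $\Sigma$ is stable under $\iota$. So $\iota$ has no fixed point
on $Y$. Its fixed locus in $\cY$ is proper over $\CC[[s]]$ and misses the special
fiber. Hence it is empty.

\begin{lemma}\label{lem:k3}
The generic fiber of $\cY$ is a K3 surface of degree $20$. The involution $\iota$ acts
freely on it, and the quotient is an Enriques surface.
\end{lemma}

\subsection{Twisting}\label{sec:twist}

Let $\Omega$ be an algebraic closure of $\CC((s))$, with its $s$-adic valuation. We
embed $A_5$ in $\PGL_2(\CC)$ and we let it act on the rational function field
$\Omega(z)$. The fixed field is a rational function field $K=\Omega(t)$, and we have a
surjection $\rho:\Gamma\rightarrow A_5$. Let $v$ be an extension to $\bar K$ of the
Gauss valuation on $\Omega(z)$. This Gauss valuation is invariant under $\PGL_2(\CC)$.
So the decomposition group satisfies $\rho(D)=A_5$.

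Let $X/K$ be the twist of $\cY\otimes K$ by $\rho$. The set $X(\bar K)$ is
$\cY(\bar K)$, with the Galois action
\[\sigma*y=\rho(\sigma)(\sigma y).\]
The involution $\iota$ commutes with $A_5$, so it acts on $X$. By Lemma~\ref{lem:k3}, $X$
is a K3 surface and $X'=X/\iota$ is an Enriques surface.

For $y\in\cY(\bar K)$, let $\Phi(y)$ be the set of vertices $a$ such that the coordinate
$x_a(y)$ has minimal valuation. The reduction of $y$ lies on $Y$. So $\Phi(y)$ is a
vertex, an edge or a triangle of $\Sigma$. For $\sigma\in D$ we have
\[\Phi(\sigma*y)=\rho(\sigma)\Phi(y).\]
Let $E/K$ be a finite normal extension such that $X'(E)$ is not empty, and let
$y\in X(\bar K)$ lie above a point in $X'(E)$. The pair $\{y,\iota y\}$ is stable under
$\Gamma_E$. So the group $\rho(D\cap\Gamma_E)$ stabilizes the pair of opposite simplices
$\{\Phi(y),\iota\Phi(y)\}$. The stabilizer of such a pair in $A_5$ has order $10$, $4$
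or $6$. But $\rho(D\cap\Gamma_E)$ is normal in the simple group $\rho(D)=A_5$. So it is
trivial, and $A_5$ is a quotient of $D/(D\cap\Gamma_E)$. This shows that $X'$ requires
$A_5$. So does $X$, since it maps to $X'$.

Finally $\Omega$ is algebraically closed, of characteristic zero, and has the
cardinality of the continuum. It is isomorphic to $\CC$, and $K$ is isomorphic to
$\CC(t)$.

\begin{theorem}\label{th:k3}
There exist a K3 surface and an Enriques surface over $\CC(t)$ that both require $A_5$.
They have no solvable point.
\end{theorem}

\section{Remaining cases}\label{sec:rem}

\subsection{Bielliptic surfaces}

We consider fields of characteristic zero. A bielliptic surface maps onto its Albanese
torsor. This torsor and all fibers of the map are smooth curves of genus one. If genus
one curves always have solvable points, we can choose a solvable point on the base and
then a solvable point in its fiber.

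Conversely, let $C$ be a genus one curve. After a solvable extension its Jacobian has a
rational point $T$ of order $2$. For any elliptic curve $C'$, the quotient of
$C\times C'$ by the involution $(x,y)\mapsto(x+T,-y)$ is a bielliptic surface. A solvable
point on it lifts to $C\times C'$ over an extension of degree at most $2$, and gives a
solvable point on $C$. So the existence of solvable points on all bielliptic surfaces in
characteristic zero is equivalent to P\'al's conjecture in characteristic zero.

\subsection{Genus one curves and global fields}

Lemma~\ref{lem:obs} cannot give a counterexample to that conjecture by the construction
in Section~\ref{sec:cons}: for an elliptic curve the module $P$ has order at most $p$, so
its automorphism group is abelian. The lemma gives no obstruction over global fields
either, because their residue fields are finite. We do not know whether every torsor
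under an abelian surface over $\QQ$ has a solvable point. Theorem~\ref{th:general} shows
that a proof of this could not extend to $\QQ(t)$.

\end{document}
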